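\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Ree}{Re}

\begin{document}

\title[Zeros and signs of discrete harmonic functions]{On the zeros and signs of discrete harmonic functions on $\Z^2$: structure and sharp densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

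\begin{abstract}
Buhovsky, Logunov, Malinnikova, and Sodin proved that a discrete harmonic function vanishing on a large portion of $\Z^2$ is zero, and asked for the critical portion. We show that it equals $(27-4\sqrt2)/41=0.5205\ldots$, and that the critical portion of a single square is $3/5$. Both values come from a Skolem--Mahler--Lech theorem valid for every harmonic function, with no growth assumption: up to a set of small density, the zeros form periodic patterns inside diagonal rectangles whose perimeters obey a sharp inequality. The same method shows that a harmonic function is constant if its negative set has uniform upper density less than $1/4$, which is also sharp.
\end{abstract}

\maketitle

\section{Introduction}

We call $u:\Z^2\to\R$ \textit{harmonic} when its value at each site is the average of its values at the four neighboring sites. Write $Q_N=[-N,N]^2\cap\Z^2$, let $\|\cdot\|_{Q_N}$ be the maximum norm on $Q_N$, and put
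\[
\delta_N^0(u)=\frac{|Q_N\cap\{u=0\}|}{|Q_N|},\qquad
\delta_N^-(u)=\frac{|Q_N\cap\{u<0\}|}{|Q_N|}.
\]
Lower and upper limits as $N\to\infty$ are denoted by $\underline\delta^0$, $\overline\delta^0$, and so on. A property holds on a $1-\eps$ \textit{portion} of $\Z^2$ if it holds at $(1-\eps)|Q_N|$ or more sites of $Q_N$ for all large $N$.

Buhovsky, Logunov, Malinnikova, and Sodin \cite{BLMS} discovered that, for small $\eps$, a harmonic function bounded on a $1-\eps$ portion of $\Z^2$ is constant. Their method entered the theory of Anderson localization through \cite{DS}, and their theorem was extended to periodic planar graphs in \cite{BCG}. Recently, Gaitan Montejo, Garz\'on, and Madrid \cite[Theorem 1.4]{GGM} obtained the one-sided version:
\begin{equation}\label{eq:GGM}
\text{there is $\eps_*>0$ such that every harmonic $u$ with $\overline\delta^-(u)\leq\eps_*$ is constant.}
\end{equation}
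For functions of polynomial growth they also found the optimal threshold, $\sqrt2-1$.

Without a growth assumption, these theorems give only a small constant. This is so even for the underlying uniqueness statement, that a harmonic function vanishing on a $1-\eps$ portion of $\Z^2$ is zero. Two examples in \cite[Section 1.2]{BLMS} vanish on half of the lattice. One vanishes on a diagonal half-plane. The other, due to Chelkak, is
\begin{equation}\label{eq:chelkak}
u(x)=\sin(\pi x_1/2)\,(2+\sqrt3)^{x_2},
\end{equation}
which is also bounded on three quarters of $\Z^2$. The following was asked there.

\begin{question}\label{q:main}
What is the precise value of $\eps$ in the uniqueness statement? Is it the same as in the theorem for bounded functions?
\end{question}

Our first result answers this question. The critical portion is not one half.

\begin{theorem}\label{thm:sharp}
Let $\kappa=(27-4\sqrt2)/41=0.5205\ldots$
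\begin{enumerate}
\item[(i)] Every non-zero harmonic function satisfies $\underline\delta^0(u)\leq\kappa$, and equality is attained.
\item[(ii)] We have
\[
\lim_{N\to\infty}\ \max\{\delta_N^0(u): u\text{ harmonic},\ u(0)\neq0\}=\frac35 .
\]
In particular $\overline\delta^0(u)\leq3/5$ for every non-zero harmonic $u$. Equality is attained.
\end{enumerate}
\end{theorem}

Thus the threshold in Question \ref{q:main} is $\eps=(14+4\sqrt2)/41$. It differs from the threshold for bounded functions, which is at most $1/4$ by \eqref{eq:chelkak}. Part (ii) says that the smallest possible support in $Q_N$ has $(2/5+o(1))|Q_N|$ sites. The order $N^2$ was known from \cite{BLMS} and \cite[Theorem 1.3]{BCG}; see \cite{Wang} for higher dimensions.

We deduce Theorem \ref{thm:sharp} from a description of the zero set of an arbitrary harmonic function. It uses the diagonal coordinates $s=x_1+x_2$ and $t=x_1-x_2$. A \textit{box} is a product $B=I\times J$ of two intervals of integers, possibly infinite, in the $(s,t)$-plane. Functions are evaluated at the sites in $B$, that is, where $s+t$ is even. We put $\per(B)=|I|+|J|$ and $\per(\emptyset)=0$.

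\begin{theorem}\label{thm:SML}
For every $\eps>0$ there are $q,N_0\in\Z^+$ with the following property. For every harmonic $u$ there are pairwise disjoint boxes $B_i$, and sets $Z_i\subseteq\Z^2$ invariant under $q\Z^2$, such that:
\begin{enumerate}
\item[(a)] $u$ vanishes on $B_i\cap Z_i$, and either $Z_i=\Z^2$ or $Z_i$ has density at most $1/2$;
\item[(b)] for all $x\in\Z^2$ and $N\geq N_0$, at most $\eps|Q_N|$ zeros of $u$ in $x+Q_N$ lie outside $\bigcup_i(B_i\cap Z_i)$;
\item[(c)] $\sum_i\per(B_i\cap R)\leq\per(R)$ for every bounded box $R$.
\end{enumerate}
Moreover, on each $B_i$ the function $u$ agrees with an element of a finite-dimensional translation-invariant space that depends only on $\eps$.
\end{theorem}

By (c), a number of boxes depending only on $\eps$ accounts for almost all the zeros in any large square. The theorem is an analogue of the Skolem--Mahler--Lech theorem \cite{Lech}, by which the zeros of a linear recurrence sequence are eventually periodic. Here, however, the solution space is infinite-dimensional and its elements can grow arbitrarily fast.

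The mechanism behind Theorem \ref{thm:SML} is a local regularity property of all harmonic functions. A \textit{plane wave} is a function $W(y)=\Ree(c\,e^{\zeta\cdot y})$ with $c\in\C$, $\zeta\in\C^2$, and $\cosh\zeta_1+\cosh\zeta_2=2$.

\begin{theorem}\label{thm:waves}
For all $\eps>0$ and $L\geq1$ there is $N_0$ such that, for every harmonic $u$ and every $N\geq N_0$, all but $\eps|Q_N|$ sites $x\in Q_N$ satisfy one of the following:
\begin{enumerate}
\item[(a)] $\|u(x+\cdot)-W\|_{Q_L}\leq\eps\|u(x+\cdot)\|_{Q_L}$ for some plane wave $W$;
\item[(b)] $|u(x+d)+u(x)|<\eps|u(x)|$ for $d=(1,1)$ or $d=(1,-1)$.
\end{enumerate}
\end{theorem}

This regularity also yields the sharp form of \eqref{eq:GGM} when density is measured uniformly over all squares.

\begin{corollary}\label{cor:onesided}
If $u$ is harmonic and $\limsup_{N\to\infty}\sup_x\delta_N^-(u(x+\cdot))<1/4$, then $u$ is constant. The example \eqref{eq:chelkak} shows that $1/4$ is optimal.
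\end{corollary}

We do not determine the thresholds for boundedness or non-negativity in centered squares. Also, our proofs give no effective values of $q$ and $N_0$.

\subsection{Outline of the proofs}
A harmonic function has only $O(N)$ saddles in $Q_N$, and the same holds for every linear combination of its translates. If the discrete gradients at three sites are linearly independent, then some such combination has a saddle. So, near a typical site, $u$ almost satisfies a second difference equation. This confines it to a finite-dimensional space, and Poincar\'e recurrence reduces that space to a plane wave.

Exact zeros are not visible in an approximation. We therefore take local limits with values in an ordered vector space, which retains cancellations of all orders, and find a plane wave on every sublattice. A wave vanishes on at most half of a sublattice, so a zero--one law forces a typical zero to lie in a full lattice of zeros. The saddle count then gives the perimeter inequality, and Theorem \ref{thm:sharp} becomes a packing problem for rectangles, which we solve exactly.

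Several ingredients have earlier sources. The saddle count is the discrete index formula of \cite{BL,GGT}. The closest predecessor of the perimeter inequality is the topological lemma of \cite{BCG}, and the absence of saddles is used for stationary harmonic functions in \cite{BR}. Lemma \ref{lem:lines} and the summation device in Lemma \ref{lem:extend} come from \cite{BLMS}. Lemma \ref{lem:two} is a case of the Harnack property of spectral curves \cite{KOS}. Compact spaces of orderings were studied in \cite{Sikora}. We prove what we need of these facts; \eqref{eq:GGM} is used only for Corollary \ref{cor:onesided}.

\subsection{Organization of the paper}
Sections \ref{sec:saddles} and \ref{sec:filters} contain the topological and algebraic tools. In Section \ref{sec:limits} we classify local limits and prove Theorem \ref{thm:waves} and Corollary \ref{cor:onesided}. Theorem \ref{thm:SML} is proved in Section \ref{sec:SML}, and Theorem \ref{thm:sharp} in Section \ref{sec:packing}.

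\section{Saddles and zero boxes}\label{sec:saddles}

We say that $f$ has a \textit{saddle} at $x$ if $f(x\pm e_1)>f(x)>f(x\pm e_2)$ for all choices of signs. We write $B^{-k}$ and $B^{+k}$ for the box $B$ with each finite side moved inward or outward by $k$.

Call the integer points of the $(s,t)$-plane \textit{nodes}, and the unit segments between them \textit{links}. Each node is a site or the center of a face of $\Z^2$, and each link joins a site $x$ to a face containing it. Let $f$ be harmonic. In a given bounded region, add a small multiple of $x_1+x_2$ to $f$, so that adjacent sites have different values and all strict inequalities between them are preserved. Assign a link to its site $x$ if $f(x)$ lies between the values at the two neighbors of $x$ on the face. Otherwise assign it to the face.

No site is a local extremum, so every site receives two or four links, and a saddle receives four. A face receives one link for each local extremum of $f$ along its boundary, hence also two or four. The \textit{index} of a node is the number of links it receives minus two. For a bounded box $R$, let $\ind(R)\geq0$ be the total index of its nodes, and let $\out(R)$ count the links that leave $R$ and are assigned to their outer end. A box with $m$ columns and $n$ rows has $2mn-m-n$ internal links, and $2(m+n)$ links leave it. Therefore
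\begin{equation}\label{eq:index}
\ind(R)+\out(R)=\per(R).
\end{equation}
Taking $R=[-2N,2N]^2$, which contains $Q_N$, we obtain the following.

\begin{lemma}\label{lem:saddles}
A harmonic function has at most $4N+1$ saddles in $Q_N$.
\end{lemma}

A \textit{zero box} of $f$ is a box with at least two rows and two columns on which $f$ vanishes. The next lemma is stated for the right side of a box, and holds for the other sides by symmetry.

\begin{lemma}\label{lem:lines}
Let $B$ be a zero box of a harmonic function $f$, with last column $s=b$. Suppose that, within the rows of $B$, $f$ does not vanish identically on $s=b+1$. Then, within these rows, $f(b+j,t)=(-1)^{x_2}p_j(t)$ for each $j\geq1$, where $p_j$ is a polynomial of degree exactly $j-1$.
\end{lemma}

\begin{proof}
Define $p_j$ by this formula for $j\geq-1$, so that $p_{-1}=p_0=0$. Harmonicity reads
\[
p_{j+1}(t+1)-p_{j+1}(t-1)=4p_j(t)+p_{j-1}(t+1)-p_{j-1}(t-1).
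\]
Hence $p_1$ is a non-zero constant, and the claim follows by induction.
\end{proof}

Every zero box lies in a maximal one. Just outside each finite side of a maximal zero box, $f$ is non-zero and alternates in sign.

\begin{lemma}\label{lem:perimeter}
Two distinct maximal zero boxes of a harmonic function share at most one node, which is a corner of both. If $B_1,\dots,B_n$ are distinct maximal zero boxes that meet a bounded box $R$, then
\[
\sum_{i=1}^n\per(B_i\cap R)\leq\per(R)+32n .
\]
\end{lemma}

\begin{proof}
Suppose two maximal zero boxes meet and have two rows in common. Neither can extend past the other in the $s$-direction, since $f$ has no zeros just outside a side. So they have the same columns, and by symmetry the same rows. This proves the first claim.

Consider a link from $(b,t)\in B_i$ to $(b+1,t)\notin B_i$, where $t$ is not an extreme row of $B_i$. If $(b,t)$ is a site, then $f(b,t)=0$ lies strictly between $f(b+1,t\pm1)$. If $(b+1,t)$ is a site, then its value is non-zero, while $f(b,t\pm1)=0$. In both cases the link is assigned to $(b,t)$. Thus at most $8$ links leaving $B_i$ are assigned to their outer end.

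Any other link leaving $B_i\cap R$ leaves $R$. The boxes become disjoint when their corners are removed, and each node has four links and index at most $2$. Hence
\[
\sum_i\ind(B_i\cap R)\leq\ind(R)+8n,\qquad\sum_i\out(B_i\cap R)\leq\out(R)+24n .
\]
Now apply \eqref{eq:index}.
\end{proof}

\section{Filters}\label{sec:filters}

A \textit{filter} is a Laurent polynomial $G=\sum_yG_yz^y$ in $z=(z_1,z_2)$. It acts by $Gu(x)=\sum_yG_yu(x+y)$, and its \textit{radius} is the largest $|y|_1$ with $G_y\neq0$. Harmonicity means $Pu=0$, where
\[
P=z_1+z_1^{-1}+z_2+z_2^{-1}-4 .
\]
This polynomial is irreducible over $\C$. Indeed, $z_1z_2P$ is a quadratic in $z_1$ with coprime coefficients, and its discriminant $(z_2-1)^2(z_2^2-6z_2+1)$ is not a square. We write $\ker G$ for the space of real \emph{harmonic} functions annihilated by $G$.

\begin{lemma}\label{lem:two}
Two zeros of $P$ with the same values of $|z_1|$ and $|z_2|$ are equal or complex conjugate.
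\end{lemma}

\begin{proof}
For $z=(e^{a+i\alpha},e^{b+i\beta})$ the equation is $\cosh(a+i\alpha)-1=1-\cosh(b+i\beta)$. Comparing moduli and real parts gives
\[
\cosh a-\cos\alpha=\cosh b-\cos\beta,\qquad\cosh a\cos\alpha+\cosh b\cos\beta=2 .
\]
So $a$ and $b$ determine $\cos\alpha$ and $\cos\beta$. It remains to exclude that both $(\alpha,\beta)$ and $(\alpha,-\beta)$ are solutions with $\sin\alpha\sin\beta\neq0$. In that case the imaginary parts give $a=b=0$, and then $\cos\alpha=1$, a contradiction.
\end{proof}

For $q\geq1$, let $F_q=\prod P(\omega_1z_1,\omega_2z_2)$, where the product runs over the pairs $\omega\neq(1,1)$ of $q$th roots of unity. This filter has rational coefficients and radius less than $q^2$, and it is not divisible by $P$. It can be computed from the values on any single coset of $q\Z^2$.

\begin{lemma}\label{lem:conductor}
For every $x\in\Z^2$, we have $z^xF_q\equiv q^2\sum_{y\in q\Z^2}(F_q)_{y-x}z^y\pmod P$.
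\end{lemma}

\begin{proof}
The right side is the sum of the images of $z^xF_q$ under all the substitutions $z_j\mapsto\omega_jz_j$. For $\omega\neq(1,1)$, the image contains the factor $P$.
\end{proof}

\begin{lemma}\label{lem:finite}
For every $k$ there is $C$ such that the following holds for each real filter $H$ of radius at most $k$ that is not divisible by $P$.
\begin{enumerate}
\item[(a)] If $u$ is harmonic and $Hu=0$ on a box $R$ with $R^{-2C}\neq\emptyset$, then $u$ agrees on $R^{-C}$ with an element of $\ker H$.
\item[(b)] If $q\geq1$ and $v\in\ker H$ vanishes on $x+(q\Z^2\cap Q_{Cq})$, then $v$ vanishes on $x+q\Z^2$. In particular, $\ker H$ is finite-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
The involution $\iota(z_1,z_2)=(z_2^{-1},z_1^{-1})$ fixes $\tau=z_1/z_2$ and $\xi=z_1+z_2^{-1}$, and $P=(1+\tau^{-1})\xi-4$. The invariant filter $H\cdot(H\circ\iota)$ is a polynomial in $\xi$ and $\tau^{\pm1}$. After multiplication by a power of $1+\tau^{-1}$, it is congruent modulo $P$ to a Laurent polynomial $h(\tau)$. Since $P$ is prime, $h\neq0$. All degrees are bounded in terms of $k$. The same applies to $z_1z_2$ in place of $\tau$.

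In (a), it follows that on $R^{-C}$ the function $u$ satisfies a non-trivial recurrence along each of the two diagonal directions. Their orders are bounded in terms of $k$, and we take $C$ much larger. The sites split into two cosets of the lattice generated by $(1,\pm1)$, and each coset meets $R^{-C}$ in a product grid. Hence $u|_{R^{-C}}$ extends uniquely to a solution $v$ of both recurrences on $\Z^2$. The functions $Pv$ and $Hv$ solve the same recurrences and vanish on $R^{-C-k-1}$, so they vanish everywhere.

For (b), note that $\prod_{\omega^q=1}h(\omega\tau)$ is a Laurent polynomial in $\tau^q$ that annihilates $v$. So $v$ satisfies recurrences of bounded order with steps $q(1,-1)$ and $q(1,1)$. These propagate the zeros over $x+q\Z^2$.
\end{proof}

\section{Local limits: Proof of Theorem \ref{thm:waves}}\label{sec:limits}

\subsection{A compact space of harmonic functions}
Let $\mathcal A=\Q[z_1^{\pm1},z_2^{\pm1}]/(P)$. Let $\Omega$ be the set of odd maps $\sigma:\mathcal A\to\{-1,0,1\}$ for which $\{\sigma\geq0\}$ is closed under addition and under multiplication by positive rationals. With the product topology, $\Omega$ is compact and metrizable.

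Each $\sigma\in\Omega$ makes $\mathcal A/\{\sigma=0\}$ a totally ordered vector space over $\Q$. Let $U(x)$ be the class of $z^x$. Then $U$ is a harmonic function with values in this space, and $\sigma(G)$ is the sign of $GU(0)$. We identify $\sigma$ with $U$. The group $\Z^2$ acts on $\Omega$ by translating $U$. Any condition on the signs of finitely many rational combinations of values of $U$ defines a set that is both open and closed.

A real harmonic function $u$ gives the point $\sigma(G)=\operatorname{sign}Gu(0)$ of $\Omega$. Let $\mu_{u,N}$ be the law of the point given by $u(x+\cdot)$, with $x$ uniform in $Q_N$. Let $\mathcal M$ be the set of translation-invariant probability measures on $\Omega$ under which, almost surely,
\begin{equation}\label{eq:nosaddle}
GU\text{ has no saddle, for every rational filter }G .
\end{equation}
The set $\mathcal M$ is weakly compact. Since $Gu$ is harmonic, Lemma \ref{lem:saddles} shows that
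\begin{equation}\label{eq:limits}
\text{every weak limit of $\mu_{u_n,N_n}$, with $u_n$ harmonic and $N_n\to\infty$, belongs to $\mathcal M$.}
\end{equation}

In an ordered vector space, write $a=O(\gamma)$ if $|a|\leq n|\gamma|$ for some integer $n$. If also $\gamma>0$, put $\st(a/\gamma)=\sup\{r\in\Q:r\gamma\leq a\}\in\R$. This is $\Q$-linear in $a$, and $\st(a/\gamma)>0$ implies $a>0$. Suppose that $U=O(\gamma)$ on a set $S$, where $\gamma=|U(y)|>0$ for some $y\in S$. Then we call $W=\st(U/\gamma):S\to\R$ the \textit{leading term} of $U$ on $S$. It is non-zero and unique up to a positive factor. On a finite set it exists unless $U$ vanishes there.

\subsection{Classification of local limits}
Fix $q\geq1$, and put $\Lambda=q\Z^2$ and $F=F_q$. For rational $\eps\in(0,1)$, call $y\in\Lambda$ \textit{$\eps$-alternating} if
\[
|U(y+qd)-(-1)^qU(y)|<\eps|U(y)|\qquad\text{for }d=(1,1)\text{ or }d=(1,-1).
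\]
Such a site is not a zero of $U$.

\begin{proposition}\label{prop:trichotomy}
Let $\mu\in\mathcal M$. Almost surely, exactly one of the following holds:
\begin{enumerate}
\item[(I)] $U$ vanishes on $\Lambda$;
\item[(II)] $U$ has a leading term on $\Lambda$, and it is the restriction of a plane wave;
\item[(III)] $U$ has no leading term on $\Lambda$, and every $y\in\Lambda$ is $\eps$-alternating for every $\eps$.
\end{enumerate}
\end{proposition}

The proof uses two deterministic lemmas. The first produces the second difference equation.

\begin{lemma}\label{lem:relation}
Let $U$ satisfy \eqref{eq:nosaddle}, and let $W$ be its leading term on $\Lambda\cap R$, where $R$ is a box, possibly the whole plane. Then $W$ extends to a real harmonic function $\widetilde W$ on $\Z^2$ such that $H\widetilde W=0$ on $R^{-q^2}$. Here $H$ is a real filter of radius at most $q^2$ that is not divisible by $P$.
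\end{lemma}

\begin{proof}
The map $G\mapsto\st(GU(0)/\gamma)$ is $\Q$-linear on the subspace of $\mathcal A$ spanned by the $z^y$ with $y\in\Lambda\cap R$. Extend it linearly to $\mathcal A$, and let $\widetilde W(x)$ be its value at $z^x$. Put $V=F\widetilde W$. By Lemma \ref{lem:conductor}, $V=\st(FU/\gamma)$ on $R^{-q^2+1}$.

For $x\in R^{-q^2}$, the gradient $(V(x+e)-V(x))_{|e|=1}$ lies in the hyperplane of vectors in $\R^4$ with sum zero. The gradients at saddles form a non-empty open cone in this hyperplane. If the gradients of $V$ spanned the hyperplane, some rational combination of them, with coefficients $g_x$, would lie in the cone. Then $(\sum g_xz^x)FU$ would have a saddle at $0$, contrary to \eqref{eq:nosaddle}.

Hence there are real numbers $c_e$, not all equal, such that $G=\sum_{|e|=1}c_e(z^e-1)$ annihilates $V$ on $R^{-q^2}$. This filter is not divisible by $P$. Take $H=GF$.
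\end{proof}

The second lemma deals with regions of very fast growth. Let $K$ be a sufficiently large constant depending on $q$. Call a box $R$ \textit{level} if, for every $y\in\Lambda$ with $y+Q_K\subseteq R$,
\[
U=O\Big(\max_{\Lambda\cap(y+Q_K)}|U|\Big)\quad\text{on }\Lambda\cap R .
\]
Boxes containing no such square are level.

\begin{lemma}\label{lem:peel}
Let $U$ satisfy \eqref{eq:nosaddle}. Every bounded box $R$ contains a level box $R_*$ such that all but $C(q,\eps)\per(R)$ sites of $\Lambda\cap(R\setminus R_*)$ are $\eps$-alternating.
\end{lemma}

\begin{proof}
Suppose $R$ is not level. Then the leading term $W$ on $\Lambda\cap R$ vanishes on $\Lambda\cap(y+Q_K)$ for some square $y+Q_K\subseteq R$. Take $\widetilde W$ and $H$ from Lemma \ref{lem:relation}. By Lemma \ref{lem:finite}(a), $\widetilde W$ agrees on $R^{-C}$ with some $v\in\ker H$, where $C=C(q)$. As $K$ is large, Lemma \ref{lem:finite}(b) shows that $v$ vanishes on $\Lambda$. Replacing $\widetilde W$ by $\widetilde W-v$, we obtain a harmonic extension of $W$ that vanishes on $R^{-C}$.

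Let $R'$ be maximal among the zero boxes of $\widetilde W$ with $R^{-C}\subseteq R'\subseteq R$. Since $W\neq0$, we have $R'\neq R$. Apart from at most $4C^2$ nodes near the corners, $R\setminus R'$ consists of at most $4C$ segments parallel to the sides of $R'$. By Lemma \ref{lem:lines}, on each segment $\widetilde W$ is an alternating sign times a non-zero polynomial $p$ of degree less than $C$.

The inequality $|p(t+2q)-p(t)|<\eps|p(t)|$ holds whenever $t$ is far enough from the complex roots of $p$, in terms of $q$ and $\eps$ only. Strict inequalities pass from $W$ to $U$. So all but $C(q,\eps)$ sites of $\Lambda\cap(R\setminus R')$ are $\eps$-alternating. Repeat the argument with $R'$. Each step decreases $\per$, so a level box is reached in at most $\per(R)$ steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trichotomy}]
For $M\geq K$, let $\mathsf L_M$ be the event that $U=O(\max_{\Lambda\cap Q_K}|U|)$ on $\Lambda\cap Q_M$. Apply Lemma \ref{lem:peel} to $R=[-L,L]^2$. If $y\in\Lambda$ and $y+Q_M\subseteq R_*$, then $U(y+\cdot)\in\mathsf L_M$. So there are only $O(L)$ sites $y\in\Lambda\cap R$ that are not $\eps$-alternating and have $U(y+\cdot)\notin\mathsf L_M$. Taking expectations and letting $L\to\infty$, we see that $0$ is almost surely $\eps$-alternating outside $\mathsf L_M$. If $U$ neither vanishes on $\Lambda$ nor has a leading term there, then some $\mathsf L_M$ fails. By invariance, (III) holds almost surely in this case.

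Now suppose that $U$ has a leading term $W$ on $\Lambda$. By Lemmas \ref{lem:relation} and \ref{lem:finite}(b), the $\Lambda$-translates of $W$ span a finite-dimensional space $X$. The class of $W$ modulo positive scalars depends measurably and equivariantly on $U$, and it lies in a space with a countable base. Let $T$ be the translation by $qe_1$ or $qe_2$. By Poincar\'e recurrence, almost surely there are $n_j\to\infty$ and $c_j>0$ such that $c_jT^{n_j}W\to W$ pointwise. Translations commute, so $c_jT^{n_j}$ tends to the identity on $X$. The Jordan form shows that $T$ is diagonalizable over $\C$, with all eigenvalues of the same modulus.

Thus $W$ is a linear combination of exponentials on $\Lambda$ that all have the same modulus. The filter $PF$ is supported on $\Lambda$ and annihilates $W$. Since $PF=\prod_\omega P(\omega_1z_1,\omega_2z_2)$, each of these exponentials is the restriction of $y\mapsto z^y$ for a zero $z$ of $P$. By Lemma \ref{lem:two} they form at most one conjugate pair, which gives (II).
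\end{proof}

We record a consequence. In case (II), write $W(y)=\Ree(c\,e^{\zeta\cdot y})$. Its zeros are the sites where $c\,e^{\zeta\cdot y}$ is imaginary. As $W\neq0$,
\begin{equation}\label{eq:coset}
\text{the zero set of $W$ in $\Lambda$ is empty or a coset of a proper subgroup of $\Lambda$.}
\end{equation}
In particular, $W$ cannot vanish at all of $0$, $qe_1$, and $qe_2$.

\begin{proof}[Proof of Theorem \ref{thm:waves}]
We may assume that $\eps\in(0,1)$ is rational. Consider the set of $U\in\Omega$ such that $U$ vanishes on $Q_L$, or $0$ is $\eps$-alternating with $q=1$, or the leading term on $Q_L$, normalized to have norm one, is at distance less than $\eps$ from a plane wave. This set is open, because the normalized leading term is continuous where it exists. By Proposition \ref{prop:trichotomy} and \eqref{eq:coset}, it has full measure for every $\mu\in\mathcal M$. By \eqref{eq:limits}, its $\mu_{u,N}$-measure tends to $1$ uniformly in $u$.
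\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:onesided}]
Choose a weak limit $\mu$ of the measures $\mu_{u,N}$ with $\mu(U(0)<0)=\overline\delta^-(u)$. Almost surely, the signs of $U$ on each finite set are those of a translate of $u$. So $\{U<0\}$ has upper density less than $1/4$. Apply Proposition \ref{prop:trichotomy} with $q=1$.

In case (III) there are no zeros, and each positive site $x$ has a negative site among $x+(1,\pm1)$. Then $\{U<0\}$ has lower density at least $1/3$, which is excluded.

In case (II), write $W(y)=e^{p\cdot y}\cos(\theta\cdot y+\alpha)$. The phases $\theta\cdot y$ equidistribute in a closed subgroup of the circle. If this subgroup is the whole circle or has order $2$, then $\{W<0\}$ has density $1/2$. If it has order $n\geq3$, the density is at least $(\lceil n/2\rceil-1)/n\geq1/4$. Hence the subgroup is trivial. Then $\cosh p_1+\cosh p_2=2$, so $W$ is constant, and necessarily positive.

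Therefore $U\geq0$ almost surely. This gives $\overline\delta^-(u)=0$, and \eqref{eq:GGM} applies.
\end{proof}

\section{Zero sets: Proof of Theorem \ref{thm:SML}}\label{sec:SML}

We first show that a typical zero belongs to a lattice of zeros.

\begin{proposition}\label{prop:lattice}
For every $\eps>0$ there is $q$ with the following property. For every $M$ there is $N_0$ such that, if $u$ is harmonic and $N\geq N_0$, then $u$ vanishes on $x+(q\Z^2\cap Q_M)$ for all but $\eps|Q_N|$ of its zeros $x\in Q_N$.
\end{proposition}

\begin{proof}
Let $\mu\in\mathcal M$ and $\Lambda_k=k!\,\Z^2$. Let $\mathcal I_k$ be the $\sigma$-algebra of $\Lambda_k$-invariant events; these increase with $k$. Write $W_k$ for the leading term of $U$ on $\Lambda_k$, when it exists. Define
\[
\mathsf K_k=\{W_k\text{ exists and vanishes on }\Lambda_j\text{ for some }j\geq k\},\qquad\mathsf K=\bigcap_k\mathsf K_k .
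\]
These events belong to the $\sigma$-algebra generated by $\bigcup_j\mathcal I_j$.

By the ergodic theorem, $\mu(\mathsf K_k\mid\mathcal I_k)$ is the density in $\Lambda_k$ of the sites $y$ with $U(y+\cdot)\in\mathsf K_k$. These sites are zeros of $W_k$, so \eqref{eq:coset} gives $\mu(\mathsf K\mid\mathcal I_k)\leq1/2$. By L\'evy's zero--one law, $\mu(\mathsf K\mid\mathcal I_k)$ converges almost surely to the indicator of $\mathsf K$. Hence $\mu(\mathsf K)=0$.

Suppose that $U(0)=0$ and that $U$ does not vanish identically on $\Lambda_k$. Almost surely we are then in case (II), and the zero set of $W_k$ is a subgroup of $\Lambda_k$. The event that this subgroup has infinite index is null, by the ergodic theorem again, since such a subgroup has density zero. So $\mathsf K_k$ holds almost surely in this situation. It follows that
\[
g_k(\mu):=\mu\big(U(0)=0,\ U\not\equiv0\text{ on }\Lambda_k\big)\searrow0\qquad\text{as }k\to\infty .
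\]

By Proposition \ref{prop:trichotomy} and \eqref{eq:coset}, the event that $U$ vanishes on $\Lambda_k$ agrees almost surely with the event $U(0)=U(k!e_1)=U(k!e_2)=0$. The latter is open and closed, so $g_k$ is continuous on $\mathcal M$. By Dini's theorem there is $k$ with $g_k\leq\eps/2$ on $\mathcal M$. Put $q=k!$. For each $M$, the event that $U(0)=0$ and $U\not\equiv0$ on $q\Z^2\cap Q_M$ is open and closed, and has measure at most $\eps/2$ for all $\mu\in\mathcal M$. Now use \eqref{eq:limits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SML}]
Take $q$ from Proposition \ref{prop:lattice}. Let $C$ be the constant of Lemma \ref{lem:finite} for $H=F_q$, and put $\ell=\max\{16,C\}$. Let $\widehat B_i$ be the maximal zero boxes of $F_qu$ with $\widehat B_i^{-2\ell}\neq\emptyset$, and set $B_i=\widehat B_i^{-\ell}$. These boxes are disjoint by Lemma \ref{lem:perimeter}. On $B_i$, the function $u$ agrees with some $v_i$ in the finite-dimensional space $\ker F_q$. Let $Z_i$ be the union of the cosets of $q\Z^2$ on which $v_i$ vanishes.

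(a) Suppose that $Z_i$ is neither empty nor $\Z^2$, so that $v_i\neq0$. The complex harmonic functions vanishing on $Z_i$ form a non-zero space invariant under $q\Z^2$. It is finite-dimensional by Lemmas \ref{lem:conductor} and \ref{lem:finite}. Let $v$ be a common eigenvector of these translations. Then $v$ is a combination of exponentials $z^y$ with $P(z)=0$ and with $z_1^q,z_2^q$ fixed. By Lemma \ref{lem:two}, $v(y)=\alpha z^y+\beta\bar z^y$. Since $v$ has a zero, $z\neq\bar z$ and $\alpha\beta\neq0$. So its zero set, which contains $Z_i$, is a coset of a proper subgroup of $\Z^2$.

(b) Put $M=q^2+2\ell+2Cq$, and suppose that $u$ vanishes on $x+(q\Z^2\cap Q_M)$. By Lemma \ref{lem:conductor}, $F_qu$ vanishes on $x+Q_{M-q^2}$. Hence some $B_i$ contains $x+Q_{Cq}$. By Lemma \ref{lem:finite}(b), $v_i$ vanishes on $x+q\Z^2$, so $x\in B_i\cap Z_i$. Now apply Proposition \ref{prop:lattice} to the translates of $u$.

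(c) Suppose that $n\geq2$ of the boxes $B_i$ meet $R$; otherwise there is nothing to prove. For each of them, $\widehat B_i\cap R^{+\ell}=(B_i\cap R)^{+\ell}$. Lemma \ref{lem:perimeter}, applied to $R^{+\ell}$, gives
\[
\sum_i\per(B_i\cap R)\leq\per(R)+4\ell-n(4\ell-32)\leq\per(R).\qedhere
\]
\end{proof}

\section{Sharp densities: Proof of Theorem \ref{thm:sharp}}\label{sec:packing}

We now work in the continuous $(s,t)$-plane. Rectangles are closed and parallel to the axes, and $\per$ is width plus height. Sets with empty interior are given $\per=0$. After scaling by $2N$, the square $Q_{rN}$ becomes
\[
\Diamond_r=\{|s|+|t|\leq r\},\qquad|\Diamond_r|=2r^2 .
\]
A countable family of rectangles in $[-1,1]^2$ is \textit{admissible} if none contains the origin in its interior and
\begin{equation}\label{eq:adm}
\sum_B\per(B\cap R)\leq\per(R)\qquad\text{for every rectangle }R .
\end{equation}
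In particular, the interiors are disjoint. Put $A(r)=\sum_B|B\cap\Diamond_r|$ and
\[
k_0=\frac{3-2\sqrt2}{4},\qquad k_*=\frac{k_0}{1+k_0}=\frac{13-8\sqrt2}{41},\qquad\text{so that}\quad\kappa=\frac{1+k_*}{2}.
\]

\begin{proposition}\label{prop:packing}
Every admissible family satisfies
\[
\text{\rm(a)}\quad A(1)\leq\frac65,\qquad\qquad\text{\rm(b)}\quad\inf_{0<r\leq1}\frac{A(r)}{r^2}\leq1+k_* .
\]
\end{proposition}

Before proving this, we show how it gives the upper bounds.

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:sharp}]
Fix $\eps>0$, and let $u_n$ be harmonic with $u_n(0)\neq0$. Let $N_n\to\infty$. Apply Theorem \ref{thm:SML} to $u_n$, intersect the boxes with $[-2N_n,2N_n]^2$, and order them by decreasing $\per$. By (c), the boxes after the $J$th contain $O(N_n^2/J)$ sites in total. Rescale by $2N_n$ and pass to a subsequence along which the $j$th box converges for every $j$. The non-degenerate limits satisfy \eqref{eq:adm}, and for $0<r\leq1$,
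\begin{equation}\label{eq:scaling}
\limsup_{n\to\infty}\delta^0_{rN_n}(u_n)\leq\eps+\frac{A(r)}{2r^2}.
\end{equation}

At most one limit rectangle $B$ contains the origin in its interior. Since $u_n(0)\neq0$, the corresponding sets $Z_i$ have density at most $1/2$. So \eqref{eq:scaling} with $r=1$ remains true when $B$ is replaced by whichever of $B\cap\{s\geq0\}$ and $B\cap\{s\leq0\}$ has more area in $\Diamond_1$. The family is now admissible, and Proposition \ref{prop:packing}(a) gives the upper bound in (ii).

For (i), translate so that $u(0)\neq0$, and take $u_n=u$, with the same boxes for all $n$. If one of them is the whole plane, then $\underline\delta^0(u)\leq1/2+\eps$. Otherwise the box containing the origin, if there is one, has a finite side. Then the limit family is admissible. By \eqref{eq:scaling} and Proposition \ref{prop:packing}(b), $\underline\delta^0(u)\leq\eps+\kappa$.
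\end{proof}

\subsection{A single rectangle}
Let $B\subseteq[-1,1]^2$ be a rectangle whose interior does not contain the origin. Either $B$ lies in a closed quadrant, or, up to the symmetries of the square,
\begin{equation}\label{eq:straddle}
B=[g,g+a]\times[-h,h'],\qquad g\geq0,\quad0<h\leq h' .
\end{equation}
In the second case, call $B$ \textit{wide} if $h>g$. Define
\[
c_B(r)=\per(B\cap[-r,r]^2),\qquad\ell_B(r)=\frac{d}{dr}|B\cap\Diamond_r|,\qquad T_B(r)=|\{\rho\leq r:\ell_B(\rho)>0\}| .
\]
For an admissible family, $\sum_Bc_B(r)\leq4r$.

\begin{lemma}\label{lem:single}
We have
\[
\ell_B\leq2r,\qquad\ell_B\leq2T_B,\qquad\ell_B+T_B\leq c_B,\qquad|B\cap\Diamond_r|\leq\tfrac12\,r\,c_B(r).
\]
If $B$ is not wide, then $|B\cap\Diamond_1|\leq\frac12\int_0^1c_B(r)\,dr$.
\end{lemma}

\begin{proof}
Since $B$ lies in a half-plane, $\ell_B\leq2r$ and $|B\cap\Diamond_r|\leq\min\{r^2,c_B^2/4\}\leq rc_B/2$.

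Suppose $B=[\alpha,\alpha+a]\times[\beta,\beta+b]$ with $\alpha,\beta\geq0$, and let $x=r-\alpha-\beta\geq0$. Then $T_B=\min\{x,a+b\}$ and
\[
\ell_B+T_B=\min\{a,x\}+\min\{b,x\}\leq c_B,\qquad\ell_B\leq\min\{a,b,x\}.
\]
This gives $\ell_B\leq T_B$ and $\ell_B\leq c_B/2$, and hence all the claims for such $B$.

A rectangle \eqref{eq:straddle} is a union of two pieces of this kind, with $x=r-g$. Its function $T_B$ is that of the upper piece, and the lower piece adds at most $\min\{h,x\}$, and at most $T_B$, to $\ell_B$. The remaining pointwise inequalities follow.

Finally, let $h\leq g$. Put $m=1-g$ and $d=h'-h$. Then $c_B(g+x)\geq\min\{a,x\}+2h+\min\{d,x\}$. It suffices to show that
\[
\Phi(a):=|B\cap\Diamond_1|-\frac12\int_0^m\big(\min\{a,x\}+2h+\min\{d,x\}\big)\,dx\leq0 .
\]
Replacing $h$ and $h'$ by their minima with $m$ does not decrease $\Phi$, so assume $h'\leq m$. With $y=m-a$, we have $\Phi'(a)=\min\{h,y\}+\min\{h',y\}-y/2$. This is concave in $y$ and vanishes at $y=0$. Hence $\Phi$ first decreases and then increases on $[0,m]$. To conclude, note that $\Phi(0)\leq0$ and $\Phi(m)=-(m/2-h-d/2)^2$.
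\end{proof}

\subsection{Proof of Proposition \ref{prop:packing}(a)}
We may assume that the family is finite. Let $n(r)$ be the number of rectangles with $\ell_B(r)>0$. Put
\[
E(r)=A(r)-r^2,\qquad\sigma(r)=\sum_BT_B(r)-r .
\]
Then $\sigma'=n-1$ almost everywhere. By Lemma \ref{lem:single},
\[
E'\leq\min\{2\sigma,\,r-\sigma\}\ \text{ always},\qquad E'\leq0\ \text{ if }n=1,\qquad E'=-2r\ \text{ if }n=0 .
\]
Define a $C^1$ function on $\{r>0\}$ by
\[
\Psi(r,\sigma)=\begin{cases}
0,&\sigma\leq0,\\
\sigma^2,&0\leq\sigma\leq r/3,\\
r^2/5-\frac54(\sigma-3r/5)^2,&r/3\leq\sigma\leq3r/5,\\
r^2/5,&\sigma\geq3r/5 .
\end{cases}
\]
It satisfies $0\leq\Psi\leq r^2/5$, $\Psi_r\geq0$, and $0\leq\Psi_\sigma\leq r$. In the four regions, $\Psi_r+\Psi_\sigma$ equals $0$, $2\sigma$, $r-\sigma$, and $2r/5$, so it is at least $\min\{2\sigma,r-\sigma\}$. Considering the cases $n\geq2$, $n=1$, and $n=0$, we obtain
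\[
\frac{d}{dr}\Psi(r,\sigma(r))=\Psi_r+(n-1)\Psi_\sigma\geq E' .
\]
Integration gives $E(1)\leq1/5$. \qed

\subsection{Proof of Proposition \ref{prop:packing}(b)}
If no rectangle is wide, Lemma \ref{lem:single} gives $A(1)\leq\frac12\int_0^14r\,dr=1$.

Suppose some rectangle \eqref{eq:straddle} is wide with $g>0$. Apply \eqref{eq:adm} to $R=[-g,g+a]\times[-g,g]$. This rectangle contributes $a+2g$, so the others satisfy $\sum c_B(g)\leq2g$. By Lemma \ref{lem:single}, $A(g)\leq g^2$.

It remains to treat a wide rectangle with $g=0$. After a symmetry, a dilation, and intersection with $[-1,1]^2$, it becomes $[-1,0]\times[-1,1]$. The other rectangles then lie in $\{s\geq0\}$, and $E(r)=A(r)-r^2$ is their area in $\Diamond_r$. Applying \eqref{eq:adm} to $[-1,r]\times[-1,1]$ shows that they satisfy
\begin{equation}\label{eq:budget}
\sum_B\per(B\cap\{s\leq r\})\leq r\qquad(0<r\leq1).
\end{equation}

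Assume that (b) fails. Then there is $k_1\in(k_0,1)$ with the following property, where $k=k_1/(1+k_1)$: for every $\eta>0$, we can keep only finitely many rectangles and still have
\begin{equation}\label{eq:assume}
E(r)\geq kr^2\qquad(\eta\leq r\leq1).
\end{equation}
Let $[g_j,g_j+a_j]$, $j=1,2,\dots$, be the components of the union of their projections to the $s$-axis, in increasing order. Let $b_j$ be the sum of the heights of the rectangles over the $j$th component. Put
\[
H_j=\sum_{i\leq j}(a_i+b_i),\qquad E_j=\sum_{i\leq j}a_ib_i\leq H_j^2/4 .
\]
Taking $r=g_{j+1}+a_{j+1}$ in \eqref{eq:budget} gives
\begin{equation}\label{eq:gap}
g_{j+1}\geq H_j+b_{j+1}.
\end{equation}

The points $g_j$ occur at every scale. Indeed, let $r\in[\eta,1]$, and let $g_{j+1}$ be the last of them not exceeding $r$. Then $kr^2\leq E_j+b_{j+1}r\leq2g_{j+1}r$, so
\begin{equation}\label{eq:dense}
g_{j+1}\in[kr/2,\,r].
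\end{equation}

Call $j$ \textit{active} if $g_{j+1}\in[\eta,1/2]$. For $r\geq g_{j+1}$ we have $E(r)\leq E_j+(r-g_{j+1})^2$. Taking $r=(1+k_1)g_{j+1}$ and using \eqref{eq:assume}, we get
\begin{equation}\label{eq:active}
E_j\geq k_1g_{j+1}^2\qquad\text{for active }j .
\end{equation}
In particular, $y_j:=E_j/H_j^2$ lies in $[k_1,1/4]$, and $2\sqrt{k_1}\,g_{j+1}\leq H_j\leq g_{j+1}$.

For active $j$, put $\lambda=H_{j+1}/H_j$ and $X=1+b_{j+1}/H_j$. Then
\begin{equation}\label{eq:silver}
\frac{a_{j+1}b_{j+1}}{(H_j+b_{j+1})^2}=\frac{(\lambda-X)(X-1)}{X^2}\leq\frac{(\lambda-1)^2}{4\lambda}\leq k_0(\lambda^2-1).
\end{equation}
The last step holds because the maximum of $(\lambda-1)/(4\lambda(\lambda+1))$ over $\lambda\geq1$ is $k_0$, attained at $\lambda=1+\sqrt2$. Let $\theta=k_0/k_1<1$. By \eqref{eq:gap}, \eqref{eq:active}, and \eqref{eq:silver}, $E_{j+1}-E_j\leq\theta E_j(\lambda^2-1)$. Therefore
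\[
y_{j+1}\leq y_j-(1-\theta)k_1\big(1-H_j^2/H_{j+1}^2\big).
\]
The active indices are consecutive, so
\[
\sum_{j\text{ active}}\big(1-H_j^2/H_{j+1}^2\big)\leq\frac{1}{4(1-\theta)k_1}.
\]
On the other hand, every stretch of indices over which $H_j$ at least doubles contributes at least $3/4$ to this sum. By \eqref{eq:dense} and the comparability of $H_j$ with $g_{j+1}$, the number of disjoint such stretches tends to infinity as $\eta\to0$. This is a contradiction. \qed

\subsection{The extremal examples}
The examples vanish on a half-plane and on a sequence of boxes. The height of each box equals the gap that precedes it.

\begin{lemma}\label{lem:extend}
Let $1=r_0<g_1<r_1<g_2<\cdots$ be integers with $g_j-r_{j-1}=2m_j$ even. There is a harmonic function that is non-zero at every site of $\{s=1\}$ and vanishes on $\{s\leq0\}$ and on all the boxes $[g_j,r_j]\times[-m_j,m_j-1]$.
\end{lemma}

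\begin{proof}
Start with $u=0$ on $\{s\leq0\}$ and $u=(-1)^{x_2}$ on $\{s=1\}$. Harmonicity on a column prescribes the sums $u(s,t)+u(s,t+2)$ on the next one. So each new column has exactly one free parameter.

Suppose $u$ is defined on $\{s\leq r\}$. Its extensions to $\{s\leq r+2m\}$ form an affine space of dimension $2m$. We claim that one of them vanishes at the $2m$ sites of
\[
S=[r+2m-1,r+2m]\times[c,c+2m-1],
\]
for any given $c$. It suffices to show that an extension $v$ of the zero function that vanishes on $S$ is zero. We use induction on $m$, the case $m=0$ being trivial.

Let $w(s,t)=v(s,t)+v(s,t+2)$. This function is harmonic and vanishes for $s\leq r+1$. Moreover,
\begin{equation}\label{eq:sum}
4v(s,t)=w(s-1,t-1)+w(s+1,t-1).
\end{equation}
From \eqref{eq:sum} and $v|_S=0$, we see that $w$ vanishes on $[r+2m-2,r+2m-1]\times[c,c+2m-3]$. The induction hypothesis, with $r+1$ and $m-1$, gives $w=0$ for $s\leq r+2m-1$. By \eqref{eq:sum}, $v=0$ for $s\leq r+2m-2$. Each of the last two columns of $v$, in turn, is then alternating and contains a zero. So $v=0$, proving the claim.

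Apply the claim with $r=r_{j-1}$, $m=m_j$, and $c=-m_j$. Once $u$ vanishes on two consecutive columns within these rows, it alternates on the next column within the same rows. The free parameter makes it vanish there too. Continue up to the column $r_j$, and then pass to $j+1$.
\end{proof}

\begin{proof}[Proof of sharpness in Theorem \ref{thm:sharp}]
Let $E(r)$ be the area in $\Diamond_r$ of the boxes in Lemma \ref{lem:extend}. With $r=2N$, we have
\[
\delta_N^0(u)\geq\tfrac12\big(1+E(r)/r^2\big)-o(1).
\]

For (ii), take $r_1=r$ and $g_1=2r/5+O(1)$. The rescaled first box is $[2/5,1]\times[-1/5,1/5]$, and its area in $\Diamond_1$ is $6/25-1/25=1/5$. Translating by one site to make $u(0)\neq0$, we get the lower bound $3/5$ for the limit. If instead $r_j/r_{j-1}\to\infty$ and $g_j=2r_j/5+O(1)$ for all $j$, we get a single function with $\overline\delta^0(u)=3/5$.

For (i), take $\lambda=1+\sqrt2$, $r_j=\lambda^j+O(1)$, and $g_{j+1}=\sqrt2\,r_j+O(1)$. Rescale so that $r_j=1$, and let $j\to\infty$. The limit configuration is invariant under dilation by $\lambda$. It contains the rectangle
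\[
[g,g+1]\times[-b/2,b/2],\qquad g=\sqrt2,\quad b=\sqrt2-1 .
\]
The earlier rectangles lie in $\Diamond_g$, and their total area is $b/(\lambda^2-1)=k_0g^2$. For $g\leq r\leq g+b/2$, the Cauchy--Schwarz inequality gives
\[
E(r)=k_0g^2+(r-g)^2\geq k_*r^2 .
\]
On $[g+b/2,\lambda g]$ the function $E(r)-k_*r^2$ is concave, and it is non-negative at both ends. Thus $E(r)\geq k_*r^2$ over a full period, and $\underline\delta^0(u)\geq(1+k_*)/2=\kappa$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} I. Benjamini and L. Lov\'asz, Harmonic and analytic functions on graphs, \emph{J. Geom.} 76 (2003), 3--15.

\bibitem{BR} A. Bou-Rabee, Stationary harmonic functions on lattices are constant, arXiv:2611.39828.

\bibitem{BCG} A. Bou-Rabee, W. Cooperman, and S. Ganguly, Unique continuation on planar graphs, \emph{Discrete Anal.} 2025, Paper No. 16.

\bibitem{BLMS} L. Buhovsky, A. Logunov, E. Malinnikova, and M. Sodin, A discrete harmonic function bounded on a large portion of $\Z^2$ is constant, \emph{Duke Math. J.} 171 (2022), 1349--1378.

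\bibitem{DS} J. Ding and C. K. Smart, Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice, \emph{Invent. Math.} 219 (2020), 467--506.

\bibitem{GGM} J. Gaitan Montejo, C. Garz\'on, and J. Madrid, On discrete harmonic functions with non-negativity on a large portion of $\Z^2$, arXiv:2611.17483.

\bibitem{GGT} S. J. Gortler, C. Gotsman, and D. Thurston, Discrete one-forms on meshes and applications to 3D mesh parameterization, \emph{Comput. Aided Geom. Design} 23 (2006), 83--112.

\bibitem{KOS} R. Kenyon, A. Okounkov, and S. Sheffield, Dimers and amoebae, \emph{Ann. of Math.} 163 (2006), 1019--1056.

\bibitem{Lech} C. Lech, A note on recurring series, \emph{Ark. Mat.} 2 (1953), 417--421.

\bibitem{Sikora} A. S. Sikora, Topology on the spaces of orderings of groups, \emph{Bull. London Math. Soc.} 36 (2004), 519--526.

\bibitem{Wang} Y. Wang, Sparse supports of lattice eigenfunctions: quantitative growth and algebraic rigidity, arXiv:2608.01673.

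\end{thebibliography}

\end{document}
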